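# Boolean edge CSP is tractable for all delta-matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $2^{O(d)}n^{O(1)}$-time algorithm for Boolean constraint satisfaction with $n$ delta-matroid constraints of arity at most $d$, when each variable occurs at most twice. This proves the conjecture that every finite language of delta-matroids is tractable. It completes the dichotomy for Boolean edge CSP with constants, open since Feder's work of 2001.

## 1. Introduction

In a *Boolean edge CSP* we seek a set of edges in a graph such that the chosen edges at each vertex form a permitted set. Matchings with lower quotas [1] and general factors are the cases where only the number of chosen edges matters. The basic question is which local constraints make the problem tractable.

Write $z\oplus i$ for the 0/1 vector $z$ with coordinate $i$ flipped, and $z\Delta y$ for the set of coordinates where $z$ and $y$ differ. A nonempty $D\subseteq\{0,1\}^H$ is a *delta-matroid* if it satisfies the following *exchange* axiom. For $x,y\in D$ and $i\in x\Delta y$, either $x\oplus i\in D$, or $x\oplus i\oplus j\in D$ for some $j\in(x\Delta y)-i$.

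**Previous results.** Let $\Gamma$ be a finite set of Boolean relations containing both constants. Feder [7] proved that if some relation in $\Gamma$ is not a delta-matroid, then the edge CSP is as hard as the unrestricted CSP over $\Gamma$, which Schaefer classified [16]. Algorithms for delta-matroids were known in these cases:

- Symmetric delta-matroids, by Cornuéjols [4], with optimization versions in [6, 14].
- The co-independent, compact, local, binary, linear and zebra classes [5, 7, 8, 9, 10].
- Even delta-matroids, and more generally efficiently coverable ones, by Kazda, Kolmogorov and Rolínek [12]. For finite languages this subsumes the classes in the previous item, and it was the strongest known result.

The general case is recorded as a conjecture in [17] and as open in [13].

**New results.** We assume $d\ge3$ throughout.

**Theorem A.** *Given $n$ delta-matroid constraints of arity at most $d$, with each variable occurring at most twice, one can find a solution or decide that none exists in deterministic time $2^{O(d)}n^{O(1)}$.*

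Together with [7, 16], this gives the dichotomy.

**Corollary B.** *Let $\Gamma$ be a finite set of nonempty Boolean relations containing both constants. Its edge CSP is in P if $\Gamma$ is in one of Schaefer's tractable classes or consists of delta-matroids. Otherwise it is NP-complete.*

In the allocation model of [1], quotas can now be replaced by arbitrary delta-matroid rules.

**Corollary C.** *Suppose each post has at most $d$ applicants, and its admissible teams form a delta-matroid. Applicants have rational weights and may apply to any number of posts. An assignment maximizing the weight of the assigned applicants can be found in time $2^{O(d)}$ times a polynomial.*

A small relation beyond the reach of [12] is the complement in $\{0,1\}^4$ of the subcubes $100*$, $010*$, $001*$ and $1110$. It is a delta-matroid because these subcubes are pairwise at distance at least two. A cover at $0000$ in the sense of [12] must contain $1111$, and hence one of $1001,0101,0011$, which the definition of a cover forbids.

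**Method.** We do not shrink blossoms. Sections 3 and 4 give a search that may miss solutions, but whose failure forces a monotonicity property. Section 5 uses that property to explore unsolvable instances exactly. Section 6 reduces the general problem to such explorations.

Keeping a list of near-solutions is in the spirit of the Edmonds–Gallai algorithm in [15]. Guessing a vertex whose parity changes follows [4]. Below, *efficiently* means in time $2^{O(d)}n^{O(1)}$.

## 2. Circuits, networks and orbits

For $\kappa\subseteq H$, a *context* is an assignment $\sigma$ to $H\setminus\kappa$. The *face* of $D$ on $\kappa$ at $\sigma$ is $\{p:(\sigma,p)\in D\}$. A full vector supplies a context by restriction. Nonempty faces, projections and products of delta-matroids are delta-matroids.

For $z\notin D$, its *circuit* is $C(z)=\{j:z\oplus j\in D\}$.

**Lemma 1.** *Let $D$ be a delta-matroid.*

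*(a) Suppose $z\notin D$, $C(z)\ne\emptyset$, and $z'$ agrees with $z$ on $C(z)$. Then $z'\notin D$, and $C(z')$ is empty or equals $C(z)$.*

*(b) If $i,j\in C(z)$ and $\kappa\cap C(z)=\emptyset$, then $z\oplus i$ and $z\oplus j$ give the same face on $\kappa$.*

*(c) For any $z$ and any $y\in D$, some point $y'\in D$ nearest to $z$ satisfies $z\Delta y'\subseteq z\Delta y$.*

*Proof.* (a) Take $i\in C(z)$. If $z'\in D$, exchange from $z\oplus i$ toward $z'$ at $i$ gives an element of $C(z)\cap(z\Delta z')$, a contradiction. So no point agreeing with $z$ on $C(z)$ lies in $D$. This gives $z'\notin D$ and $C(z')\subseteq C(z)$. If $C(z')\neq\emptyset$, symmetry gives equality.

(b) Apply (a) to the points that differ from $z$ only on $\kappa$.

(c) Among the nearest points, take $y'$ closest to $y$. If $y'_i\ne z_i=y_i$, exchange from $y'$ toward $y$ at $i$ gives a nearest point closer to $y$. ∎

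A *network* is a loopless multigraph with a delta-matroid $D_v$ on the half-edges at each vertex $v$. It may have dangling half-edges, called *ports*. To *pin* a coordinate is to fix its value.

A *labeling* $x$ chooses $x_v\in D_v$ for every $v$. A *defect* is an edge whose halves have different labels. A *solution* is a labeling without defects. A labeling is *optimal* if it has the fewest possible defects.

Let $i$ be a half of a defect, at vertex $v$. A *move* at $i$ flips $i$ if $x_v\oplus i\in D_v$. Otherwise it flips $i$ and one other element of $C(x_v\oplus i)$.

Moves never increase the number of defects. A move that preserves this number is of the second kind, so it is reversible and preserves the parity of every $x_v$. If a labeling $y$ differs from $x$ on a defect of $x$, exchange supplies a move *toward* $y$, which changes only coordinates in $x\Delta y$.

**Lemma 2** (see [3]). *If a network has solutions, their port vectors form a delta-matroid. Given two solutions, a solution witnessing a required exchange can be found efficiently.*

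*Proof.* Perform the exchange at the vertex of the given port. This creates at most one defect. Move it toward the other solution until it disappears. At most one further port changes. ∎

The *orbit* of $x$ is the set of labelings reachable from it by moves. Call $x$ *stable* if the number of defects is constant on its orbit. Its *core* is the set of edges that are defects somewhere in the orbit.

**Lemma 3.** *A stable labeling $x$ is optimal. The orbit of any optimal labeling is a translate $\{x'\oplus t:x'\text{ in the orbit of }x\}$, where $t$ is a set of coordinates avoiding the core. Corresponding labelings have the same defects and the same moves.*

*Proof.* Let $y$ be any labeling. Choose $x'$ and $y'$ in the orbits of $x$ and $y$ at minimum Hamming distance. Every defect of $x'$ is labeled identically in $y'$, since otherwise $x'$ could move toward $y'$. Thus $x$ is optimal.

Suppose $y$ is also optimal. Then any closest $x',y'$ have the same defects. Let $i$ be a half of one, at $v$. Neither $x'_v\oplus i$ nor $y'_v\oplus i$ lies in $D_v$.

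If $C(x'_v\oplus i)$ contained some $j\in x'\Delta y'$, flipping $i,j$ in $x'$ would give equally close labelings with different defects. So by Lemma 1(a) the two circuits are equal, and $x',y'$ have the same moves.

Making the same move in both preserves $t=x'\Delta y'$, so the argument applies throughout the orbit. In particular, $t$ avoids every defect in the orbit. ∎

Thus the core consists of all defects of optimal labelings. Call a network *tight* if it has no ports, its optimum is one defect, and its core contains every edge. **The optimal labelings of a tight network form a single orbit.**

## 3. The structure at one vertex

A *local system* consists of a delta-matroid $D$ on $H$, a delta-matroid $O$ on some $H_0\subseteq H$, and fixed values on $H\setminus H_0$. We require two things.

1. The two-vertex network joining $O$ to the resulting face of $D$ is tight. Its optimal labelings $(\alpha,\beta)$, with $\alpha$ on the $D$-side, are called *pairs*. We extend both vectors by the fixed values.
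2. For every pair, $C(\beta)\subseteq H_0$.

In this section, circuits always refer to the full relation $D$.

A nonempty $\kappa\subseteq H_0$ is a *module* if swapping the $\kappa$-parts of any two pairs with defects in $\kappa$ again gives pairs. Let $X_\kappa$ be the set of $\kappa$-parts $(p,b)$ of pairs with defect in $\kappa$. Call the vectors $p$ *off-patterns* and the vectors $b$ *on-patterns*.

Fix one pair with defect in $\kappa$, and let $O_\kappa$ be its face of $O$ on $\kappa$. Together with its face of $D$, this forms a tight network whose optimal labelings are exactly $X_\kappa$. Hence $X_\kappa$ is one orbit. All off-patterns have one parity and all on-patterns have the other.

We say that $\kappa$ is *standard* at a context $\sigma$ if every on-pattern $b$ satisfies
$$(\sigma,b)\notin D\quad\text{and}\quad C(\sigma,b)\cap\kappa=\{i:(b\oplus i,b)\in X_\kappa\}.$$

**Lemma 4.** *Let $\kappa$ be a module and $(\alpha,\beta)$ a pair. Each of $\alpha|_\kappa$ and $\beta|_\kappa$ is on or off. If $C(\beta)$ meets $\kappa$, then $\beta|_\kappa$ is on. If $\alpha|_\kappa$ is off, then $\kappa$ is standard at $\alpha$.*

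*Proof.* If $j\in C(\beta)\cap\kappa$, then $(\beta\oplus j,\beta)$ is a pair with defect in $\kappa$. This proves the second claim. When the defect lies in $\kappa$, the other claims follow from the definition of a module.

Otherwise, reach the pair by moves from a pair with defect in $\kappa$, and consider the last move that leaves $\kappa$. If it is at $D$, it leaves an on-pattern on both sides. If it is at $O$, it leaves an off-pattern on both sides and a standard context. In that case the circuits of later moves at $D$ avoid $\kappa$, so the context stays standard by Lemma 1(b). ∎

At a standard context $\sigma$, a coordinate $q\notin\kappa$ is *blocked* if $(\sigma\oplus q,b)\notin D$ for every on-pattern $b$.

The module $\kappa$ is *sealed* if $C(\sigma\oplus q,p)\cap\kappa=\emptyset$ whenever $\sigma$ is standard, $q$ is blocked, $p$ is an off-pattern and $(\sigma\oplus q,p)\notin D$.

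**Proposition 5.** *Suppose $H_0$ is partitioned into sealed modules, called classes. Let $\xi$ be the $D$-side of a pair, and call each class on or off according to $\xi$. For every $\eta\in D$ there is a family $\mathcal R$ of sets of classes such that:*

*(i) For $R\in\mathcal R$, the vector equal to $\xi$ on the classes of $R$ and to $\eta$ elsewhere lies in $D$.*

*(ii) Some $R\in\mathcal R$ contains every off class.*

*(iii) If $R\in\mathcal R$ and $\kappa\in R$ is off, then some $R'\in\mathcal R$ arises from $R-\kappa$ by deleting only on classes.*

*Proof.* A *star* is a network with center $D$ and a set of *live* classes, each joined to its own leaf $O_\kappa$. Every other coordinate of $D$ is pinned or is a port. For a star $L$, let $L-\kappa$ delete the leaf of $\kappa$ and make its coordinates ports.

A star is *good* if, in every optimal labeling, every class containing a defect is standard at the center's vector.

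**Step 1: three facts.** Let $y$ be optimal in a star $L$, with $k$ defects. Suppose $\kappa$ contains a defect of $y$ and is standard, with context $\sigma$.

**(S1)** *The $\kappa$-part of $y$ lies in $X_\kappa$, all of $\kappa$ lies in the core, and $\kappa$ is standard in every translate of $y$ given by Lemma 3.*

With $\sigma$ fixed, $X_\kappa$ is a stable orbit with core $\kappa$. Lemma 3 gives the first two claims. Each circuit $C(\sigma,b)$ consists of core coordinates and pinned coordinates, which translations avoid. The translates of the points $(\sigma,p)$ lie in $D$, so Lemma 1(a) gives the third claim.

**(S2)** *The labeling $y$ is optimal in $L-\kappa$, and $\kappa$ is standard throughout its orbit there.*

Consider a move at a coordinate $q\notin\kappa$ of the center. By optimality in $L$, the coordinate $q$ is blocked and cannot be flipped alone. Since $\kappa$ is sealed, the circuit of the move avoids $\kappa$. So $\kappa$ stays standard by Lemma 1(b). Inductively, all moves in $L-\kappa$ are moves of $L$ that leave $\kappa$ untouched. They preserve the number of defects, and Lemma 3 applies.

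**(S3)** *Let $y'$ be optimal in $L$ with a defect in $\kappa$. There is a translate of $y$ in $L-\kappa$ which, completed by the $\kappa$-leaf of $y'$, is an optimal labeling $y^t$ of $L$ with one defect in $\kappa$. If $\kappa$ is standard in $y^t$, it is standard in $y'$.*

Indeed, $y'$ has at most $k-1$ defects outside $\kappa$. By (S2) and Lemma 3, it lies in the orbit of a translate of $y$ in $L-\kappa$. Moves in that orbit do not change $\kappa$. For the last claim, apply (S2) to $y^t$.

**Step 2: the initial star.** Let $L_0$ have all classes live and all other coordinates as ports. For a pair $(\alpha,\beta)$, let $G(\alpha)$ be the set of classes where $\alpha$ has an on-pattern.

The pair yields a labeling of $L_0$ with center $\alpha$. Leaves in $G(\alpha)$ copy $\alpha$. Each other leaf takes an on-pattern forming an element of $X_\kappa$ with $\alpha|_\kappa$. We show that these labelings are optimal and that $L_0$ is good.

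Call a set $G$ of classes *independent* if some labeling of $L_0$ has no defect in $G$ and at most one defect in each other class. These sets form a delta-matroid. To see this, insert a ternary even-parity vertex in each edge. For each class, join the third edges to a new vertex that has one extra port and allows at most one 1. Then apply Lemma 2.

Independent sets are closed under subsets. By Lemma 1(c), the maximal independent subsets of any set have equal size. So they form a matroid.

The set $G(\alpha)$ is independent. Suppose the pair has its defect in $\kappa$. Let $L(\alpha,\beta)$ be the star with live classes $G(\alpha)+\kappa$ and all other coordinates as ports. The pair gives it a labeling with one defect.

Every move again gives a labeling that comes from a pair. For moves at leaves this is the module property. For moves at the center it follows from Lemma 4 and condition 2. So this labeling is stable, and $G(\alpha)+\kappa$ is dependent.

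If a move at $D$ changes $\alpha$ to $\alpha'$, then $G(\alpha)$ and $G(\alpha')$ each omit one element of this dependent set. They therefore have the same span, which contains $\kappa$. All pairs lie in one orbit, and the defect visits every class. Hence every $G(\alpha)$ is a basis.

The defect sets of labelings of $L_0$ also form a delta-matroid, by the same parity vertices. If the labeling from a pair were not optimal, Lemma 1(c) would give a labeling with a proper subset of its defects. This would extend the basis $G(\alpha)$, which is impossible.

For goodness, fix $\kappa$ and let $y$ come from a pair $(\alpha,\beta)$ with defect in $\kappa$. Any $y^t$ from (S3) has exactly one defect in $L(\alpha,\beta)$, and it lies in $\kappa$. By Lemma 3, in that star $y^t$ is a translate of a labeling from a pair with defect in $\kappa$. So $\kappa$ is standard in $y^t$ by (S1). By (S3), $L_0$ is good.

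**Step 3: moving toward $\eta$.** A *position* is a good star $L$ with an optimal labeling $y$ such that:

- the center equals $\xi$ on live classes and $\eta$ on pinned coordinates;
- the classes containing defects are exactly the live off classes.

Step 2 gives a position with all classes live. We use three operations.

**(A) Pin a port whose value agrees with $\eta$.** This only shrinks the set of optimal labelings, so it preserves goodness.

**(B) Delete a live class $\kappa$ that contains a defect of $y$ or is disjoint from the core.** In either case $y$ is stable in $L-\kappa$, and its orbit there consists of restrictions of optimal labelings of $L$. In the first case this is (S2). By Lemma 3 and (S1), $L-\kappa$ is good.

**(C) Flip a port $q$.** We do this only when every port disagrees with $\eta$ and every live class meets the core. By (S1), the core then contains every edge. If $q$ can be flipped within $D$, alone or with one other port, do so and apply (A).

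Otherwise, let $k$ be the optimum of $L$, and let $L'$ be $L$ with $q$ pinned to $\eta_q$. Every labeling of $L'$ has at least $k+1$ defects. For if not, Lemma 3 gives a translate $y\oplus t$, where $t$ consists of ports and contains $q$. Exchange toward it would put us in the previous case.

Exchange toward $\eta$ now flips $q$ and a coordinate of a live class $\kappa$. This gives an optimal labeling $y'$ of $L'$ with a new defect in $\kappa$. The class $\kappa$ is on. Otherwise it would be standard in $y$, with $q$ blocked by optimality, and we would contradict sealedness.

We claim that $L'$ is good. Fix a live class $\lambda$, and take $y^*$ in the orbit of $y$ with a defect in $\lambda$. Then $\lambda$ is standard in $y^*$, and $q$ is blocked for it.

Exchange toward $\eta$ gives an optimal labeling $z=y^*\oplus q\oplus j$ of $L'$ with a new defect at $j$. The circuit $C$ of this exchange avoids $\lambda$ by sealedness, so $\lambda$ is standard in $z$. By (S3) it suffices to check the labelings $z^t$.

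Each coordinate of $C$ is pinned or lies in the core of $L'-\lambda$, so $t$ avoids $C$. By Lemma 1(a), flipping $j$ in $z^t$ gives the same circuit $C$. Flipping both $j$ and $q$ therefore gives an optimal labeling of $L$ with a defect in $\lambda$. There $\lambda$ is standard. By Lemma 1(b) it is standard in $z^t$, proving the claim.

Apply (B) to $L'$, $y'$ and $\kappa$. The result is a position.

Starting from any position, we can thus reach one without ports while deleting only on classes. Let $\mathcal R$ consist of the live sets of positions without ports. This gives (i) and (ii). For (iii), apply (B) to the off class and continue in the same way. ∎

## 4. A one-sided search

**Theorem 6.** *Given a network, a solution $x$ and a port $a$, one can efficiently do one of the following:*

- *find a solution that differs from $x$ at $a$; or*
- *conclude that for every solution $y$ with $y_a\ne x_a$, some solution differs from $y$ at $a$ and at no other port.*

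Attach $a$ to a degree-one vertex $r$ that demands the value $1-x_a$. Attach each other port to a *free* vertex, meaning a degree-one vertex with relation $\{0,1\}$. Call this network $N$. The algorithm stops whenever it meets a solution of $N$.

An *assignment* gives one value to each edge. It is a *near-solution* if it violates exactly one vertex $v$ and has a nonempty circuit there. The *type* of such a near-solution $z$ is $(v,z_v)$. Thus $x$ is a near-solution violating $r$.

### 4.1 Closed pools

Let $W$ be a *pool* of assignments of a network without ports. For a set $S$ of at most five vertices, let $W_S$ consist of the members satisfying every vertex outside $S$. Let $O_S$ be the set of their restrictions to the edges leaving $S$. The pool is *closed* if, for every such $S$:

1. $O_S$ is empty or a delta-matroid.
2. The restrictions of $W_S$ to the edges meeting $S$ are closed under flipping edges inside $S$.

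A failure of 1 is repaired by Lemma 2, and a failure of 2 by a flip. Each repair adds a new restriction for some $S$, and there are $O(n^52^{5d})$ possible restrictions. So a pool can be closed efficiently.

For a closed pool with $O_S\neq\emptyset$, let $N_S$ replace all vertices outside $S$ by one vertex with relation $O_S$. By 2, if the pool contains no solution, then $N_S$ has none.

**Consistency.** *Let $S\subseteq S'$ and $|S'|\le5$. The labelings of $N_S$ are exactly the restrictions of those labelings of $N_{S'}$ whose defects all meet $S$. This remains true if a relation in $S$ is changed.*

To lift a labeling, label everything outside $S$ by a pool member witnessing its $O_S$-vector. To restrict one, use 2 to find a member of $W_{S'}$ that agrees with all its labels outside $S$. That member lies in $W_S$.

Suppose the pool has no solution and every edge lies in the circuit of one of its near-solutions. We discard isolated vertices. Consistency then gives two facts.

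**(P1)** Every $N_S$ with $S\ne\emptyset$ is tight. An edge $uv$ is the only defect of a labeling of $N_{\{u,v\}}$. Restrict this labeling to an endpoint in $S$ and lift it to $S$.

**(P2)** If a near-solution $z\in W$ violates $g$, and $u\ne g$, then $z_u$ occurs at $u$ in an optimal labeling of $N_{\{u\}}$. To see this, move the defect in $N_{\{g,u\}}$ until it first meets $u$.

### 4.2 The algorithm

Let $N[F]$ be $N$ with all edges outside $F$ fixed to their values in $x$. Start with $F=\{a\}$ and $W=\{x\}$.

**Growth.** Close $W$ in $N[F]$. If the circuit in $N$ of one of its near-solutions contains an edge outside $F$, add that edge to $F$ and repeat.

When growth ends, (P1) gives a local system $(D_u,O_{\{u\}})$ at every vertex $u$ of $N[F]$. It also shows that no edge of $F$ meets a free vertex.

**Refinement.** Maintain a partition of $F$ into *cells*, with these invariants.

**(I1)** For every cell $K$ meeting a vertex $u$, its set $K_u$ of half-edges at $u$ is a module.

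**(I2)** For every cell $K$ and near-solution $z\in W$, the pattern $z|_{K_u}$ is on for at most one vertex $u$.

By (P2) and Lemma 4, each pattern in (I2) is on or off. The one-cell partition satisfies both invariants.

If all the modules $K_u$ are sealed, stop and report the second alternative of Theorem 6. Otherwise apply the next lemma. If it finds a new type, add that near-solution to $W$, discard the partition, and return to growth.

**Lemma 7.** *If $K_v$ is not sealed, one can efficiently find a solution, find a near-solution of $N[F]$ whose type is absent from $W$, or split $K$ into at least two cells while preserving (I1) and (I2).*

*Proof.* **Isolating $K$.** Choose a near-solution in $W$ whose circuit meets $K$. Fix all edges outside $K$ to its values, obtaining a network $N^K$. By (I2) and Lemma 4, every $K_u$ is standard in the resulting context.

Restrict all near-solutions of $W$ to $K$. Each restriction violates exactly the vertices where it is on, so it is a solution or a near-solution of $N^K$. Close this pool in $N^K$. If a member, extended by the fixed values, is a solution or a near-solution of a new type, we are done.

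Otherwise the optimal labelings of $N^K_{\{u\}}$ are exactly $X_{K_u}$. The initial restrictions give one inclusion, and the absence of new types gives the other. By (P1), every $N^K_S$ is tight.

**Forcing a second defect.** Let $\sigma,q,p$ witness that $K_v$ is not sealed. For $S\ni v$, obtain $M_S$ from $N^K_S$ by giving $v$ the face of $D_v$ on $K_v+q$ determined by $\sigma$, with $q$ as a port.

Since $\sigma$ is standard and $q$ is blocked, the optimal labelings of $N^K_S$, with $q=\sigma_q$, form a stable orbit $X_S$ of $M_S$. Its core contains every edge.

Let $M'_S$ pin $q$ to the opposite value. If $M'_S$ had a labeling with at most one defect, Lemma 3 would allow $q$ to be flipped alone throughout $X_S$. This contradicts $(\sigma\oplus q,p)\notin D_v$.

The face at $\sigma\oplus q$ is nonempty, by the choice of the witness. So exchange turns each $z\in X_S$ into a labeling $z^+=z\oplus q\oplus j$ of $M'_S$, with $j\in K_v$. It has exactly two defects: that of $z$ and the edge of $j$.

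Call distinct edges $e,f\in K$ *separated* if some $M'_S$ has a labeling with exactly these two defects. By consistency, this does not depend on $S$, provided $S$ contains $v$ and meets both edges. Indeed, we can compare $S$, through the intersection, with the set consisting of $v$ and the ends of $e$ and $f$.

Non-separation is an equivalence relation. Suppose $e,g$ are separated and $f$ is a third edge. Choose $S$ meeting all three. Take a two-defect labeling with a defect at $f$, and move its other defect toward a labeling with defects $e,g$. It cannot disappear, so it reaches $e$ or $g$. Thus $f$ is separated from one of them.

There are at least two equivalence classes, and they can be computed by enumeration. They are the new cells. Fix one of them, $Z$.

**Invariant (I1).** The *$Z$-faces* of a labeling are its faces on the half-edges of $Z$, one at each vertex. We claim that all members of $X_S$ with defect in $Z$ have the same $Z$-faces.

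Let $z$ be such a member, with defect $e$. Every possible choice of $j$ in $z^+$ has its edge separated from $e$. By Lemma 1(b), $z$ and $z^+$ have the same $Z$-faces.

Now cut the edges of $Z$ in $M'_S$ into ports. Then $z^+$ has one defect. As this defect moves in $M'_S$, with $e$ staying in place, it can neither disappear nor enter $Z$. So $z^+$ is stable in the cut network, and all circuits of its moves avoid $Z$. Its $Z$-faces are constant on the orbit.

Every remaining edge is separated from $e$, so it lies in the core of the cut network. Let $w\in X_S$ also have its defect in $Z$. By Lemma 3, $w^+$ agrees outside $Z$ with a member of the orbit of $z^+$. This proves the claim.

Swapping the $Z$-parts of $z$ and $w$ therefore gives one-defect labelings of $M_S$ with $q=\sigma_q$. They lie in $X_S$ by Lemma 3.

Taking $S=\{u,v\}$ and using consistency, the same swapping property holds for $Z_u$ within $X_{K_u}$. Since $K_u$ is a module, so is $Z_u$.

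**Invariant (I2).** The common $Z$-faces form a tight network. Hence all members of $X_S$ with defect in $Z$ have the same $Z$-parity at each vertex. At a vertex of $S$, this is the parity of the off-patterns.

Every other member of $X_S$ deviates from these parities at exactly one vertex. This is because a move leaving $Z$ flips one half-edge of $Z$, and moves outside $Z$ flip none.

Let $z\in W$ be a near-solution, and let $g$ be the vertex violated by $z|_K$. Given distinct $u,u'$ meeting $Z$, take $S=\{u,u',g,v\}$. Flipping one half-edge at $g$ turns $z|_K$ into a member of $X_S$. Whether or not that half-edge lies in $Z$, the assignment $z$ deviates at only one vertex of $M_S$. So it is not on at both $u$ and $u'$. ∎

There are $O(nd\,2^d)$ types, and fewer than $|F|$ splits between restarts. Sealedness can be checked by enumeration. So the algorithm is efficient.

### 4.3 Correctness of the second alternative

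Suppose all modules are sealed, and let $y$ be a solution of $N$. At every vertex $u\ne r$ of $N[F]$, apply Proposition 5 with $\xi=x_u$ and $\eta=y_u$. This is allowed by (P2). Choose $R_u$ as in (ii).

Call a cell $K$ *dead* if $K_u\notin R_u$ for some $u\neq r$ that it meets. While a dead cell still has a class in some $R_u$, remove that class using (iii).

Each such step is legal. A cell first dies by losing an on class, and by (I2) all its other classes are off. The cell containing $a$ is on at $r$, so it never dies.

At the end, take $x$ on the surviving cells and $y$ on all other edges. By (i), this assignment satisfies every vertex except $r$. It agrees with $x$ at $a$ and with $y$ at all other original ports. This proves Theorem 6. ∎

## 5. Exact search in unsolvable networks

**Lemma 8.** *Let $O$ be the set of port vectors of solutions of a network with at most $d$ ports. Any nonempty set of such vectors, given with witnessing solutions, can be efficiently extended to a delta-matroid $O'\subseteq O$, with witnesses, such that:*

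$(*)$ *if $\gamma\in O$ and $\beta$ is a point of $O'$ nearest to $\gamma$, then $\gamma\oplus a\in O$ for every $a\in\beta\Delta\gamma$.*

*Proof.* Close the set under exchange, using Lemma 2. Also, for each known $\beta$, each set $A$ of ports and each $a\in A$, pin the ports outside $A$ to $\beta$ and apply Theorem 6. Add any solution found. Repeat until nothing changes.

For $\gamma,\beta$ as in $(*)$, the call with $A=\beta\Delta\gamma$ cannot have succeeded, since its output would be closer to $\gamma$. Its second alternative gives $\gamma\oplus a\in O$. ∎

Now let $N$ be a network without ports, and let $x$ be a labeling with one defect. For an edge set $F$ containing the defect, let $N[F]$ fix all other edges to $x$.

Call $F$ *explored* if $N[F]$ is tight and we hold, for every $e\in F$, an optimal labeling with defect $e$. An *exit* is a half $f$ of an edge outside $F$ such that $N[F]$ has a solution when the fixed value at $f$ alone is flipped.

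If an explored set has no exit, then no move takes the defect out of it. So $x$ is stable in $N$, the network $N$ has no solution, and its core is $F$.

**Proposition 9.** *For an explored set $F$, all exits can be found efficiently, with witnesses.*

*Proof.* Let $f$ be a candidate at a vertex $w$ of $N[F]$. Let $D^0$ be the relation at $w$ in $N[F]$. Let $D^1\supseteq D^0$ be the relation obtained by allowing either value at $f$. We first note:

$(\dagger)$ If $\beta\notin D^1$ has a neighbor in $D^0$, then all its neighbors in $D^1$ lie in $D^0$.

Indeed, the circuit of $\beta$, with the original value at $f$, avoids $f$. By Lemma 1(a), flipping $f$ cannot add elements to this circuit.

Let $O$ be the set of port vectors of solutions of $N[F]-w$. Then $D^0\cap O=\emptyset$, and $f$ is an exit exactly when $D^1\cap O\ne\emptyset$. Compute $O'$ by Lemma 8, starting from the stored labelings with defects at $w$. It suffices to prove that
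$$D^1\cap O\ne\emptyset\ \Longrightarrow\ D^1\cap O'\ne\emptyset.$$

Suppose this fails. Then the two-vertex network $(D^1,O')$ is tight. Let $X$ be its single optimal orbit. By $(\dagger)$, every $(\alpha',\beta')\in X$ has $\alpha'\in D^0$.

Consider all $(\alpha,\beta)\in(D^1\setminus D^0)\times O$ with $|\alpha\Delta\beta|\le1$. There is at least one. Let $\mu$ be the least value of $\operatorname{dist}(\beta,O')$ among them, and let $T$ consist of those attaining it.

**(T1)** *If $(\alpha,\beta)\in T$, then $\beta\notin D^1$. Moreover, $(\beta\oplus j,\beta)\in T$ whenever $\beta\oplus j\in D^1$.*

If $\beta\in D^1$, then $\beta\notin D^0\cup O'$. By $(*)$, it has a neighbor in $O$ closer to $O'$, contradicting the choice of $\mu$. The second claim follows from $(\dagger)$.

**(T2)** *If $(\alpha,\beta)\in T$ and $\gamma\in O'$, then $(\alpha,\alpha\oplus j)\in T$ for some $j\in\alpha\Delta\gamma$.*

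By Lemma 1(c), we may assume that $\gamma$ is nearest to $\alpha$. Then $1\le|\alpha\Delta\gamma|\le\mu+1$. Some $j\in\alpha\Delta\gamma$ has $\alpha\oplus j\in O$. This follows from $(*)$ if $\alpha\in O$, and from Lemma 1(a) otherwise. The point $\alpha\oplus j$ is within distance $\mu$ of $O'$.

Choose $(\alpha,\beta)\in T$ and $(\alpha',\beta')\in X$ minimizing the size of $t=\alpha\Delta\alpha'$. For any minimizing choice, neither defect lies in $t$. Otherwise an exchange in $D^1$ at that defect would shorten $t$, while staying in $T$ by (T1), or in $X$.

Write $\beta'=\alpha'\oplus i$. Applying (T2) to $\beta'$ gives $(\alpha,\alpha\oplus j)\in T$ with $j\in t+i$. By the last paragraph, $j=i$.

The circuit of $\beta'$ in $D^1$ avoids $t$. For if it contained $h\in t$, then $(\alpha,\alpha\oplus i)$ and $(\beta'\oplus h,\beta')$ would be a minimizing choice whose difference $t-h+i$ contains the defect $i$.

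By Lemma 1(a), $\alpha\oplus i$ and $\beta'$ therefore have the same circuit. So every move at $D^1$ in $X$ can be copied in $T$, preserving $t$. Moves at $O'$ do not affect $t$.

Hence $t$ avoids every defect in the orbit $X$. By tightness, $t=\emptyset$. But $\alpha\notin D^0$ and $\alpha'\in D^0$, a contradiction. ∎

**Corollary 10.** *Let $O$ be the set of port vectors of solutions of a network. Given a witness for $\beta\in O$ and a port $i$ with $\beta\oplus i\notin O$, one can efficiently find all neighbors of $\beta\oplus i$ in $O$, with witnesses. If $\beta\oplus i\in O$, the procedure still halts efficiently and outputs only valid witnesses.*

*Proof.* Attach to each port a degree-one vertex demanding its value in $\beta\oplus i$. The resulting network has no solution, and we hold a labeling with one defect.

Start with $F$ equal to that defect, and repeatedly add the edge of an exit. The set stays explored, and it ends as the core. The edge at port $j$ is in the core exactly when $\beta\oplus i\oplus j\in O$, and its stored labeling is a witness. Neither the time bound nor the validity of the witnesses uses the promise. ∎

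## 6. Proofs of the main results

**Proposition 11.** *Let $F$ be explored, and let $e$ be the edge of an exit, given with its witness. One can efficiently find a solution of $N[F+e]$ or decide that none exists.*

*Proof.* Complementing $e$ if necessary, assume $x_e=0$. Subdivide $e$ by three vertices with the equality relation, and let $m$ be the middle one.

For each original vertex $w$ of $N[F+e]$, let $D$ be its relation there. Let $O$ be the set of port vectors of solutions after deleting $w$ and $m$. Write these vectors as $(\alpha;s)$, with $\alpha$ at $w$ and $s\in\{0,1\}^2$ at $m$. The exit witness gives $(\alpha_0;10)\in O$ with $\alpha_0\in D$.

Two points of $O$ are *even-neighbors*, as in [12], if they have a common neighbor outside $O$. They are *linked* if a chain of even-neighbors joins them.

Start from $(\alpha_0;10)$, and apply Corollary 10 to every point found and every port. Since $|O|\le2^{d+2}$, this is efficient, and it finds all points linked to the start. If it finds $(\alpha;11)$ with $\alpha\in D$, we have a solution. We show that this happens for some $w$ whenever a solution exists.

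The two-vertex network $(D\times\{00\},O)$ has optimum one, and its core contains every edge of $F$ at $w$. A translation from Lemma 3 vanishes on $s$, which is fixed on one side. If $w$ is an end of $e$, the translation also vanishes on the remaining coordinate, which $O$ equates with a coordinate of $s$. So the optimal labelings form a single orbit. Consequently:

$(\ddagger)$ If $\alpha\in D$ and $(\alpha;10)\in O$, then $\alpha$ has the parity of $\alpha_0$, and $(\alpha;10)$ is linked to $(\alpha_0;10)$.

Now let $\alpha\in D$ have the opposite parity. We prove by induction on $|\alpha\Delta\alpha_0|$ that every neighbor of $(\alpha;10)$ in $O$ is linked to $(\alpha_0;10)$.

By $(\ddagger)$, $(\alpha;10)\notin O$. So its neighbors in $O$ are linked to each other. If there are any, Lemma 1(a) gives one of the form $(\alpha\oplus j;10)$ with $j\in\alpha\Delta\alpha_0$.

If $\alpha\oplus j\in D$, apply $(\ddagger)$. Otherwise exchange gives $\alpha'=\alpha\oplus j\oplus j'\in D$, which is closer to $\alpha_0$ and has the parity of $\alpha$. The point $(\alpha\oplus j;10)$ is a neighbor of $(\alpha';10)$, so induction applies.

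Finally, let $y$ be a solution of $N[F+e]$. It has $y_e=1$. The total number of ones at the original vertices is even in $y$ and odd in the exit witness. So for some $w$, the vectors $y_w$ and $\alpha_0$ have opposite parity. The point $(y_w;11)\in O$ is a neighbor of $(y_w;10)$, and is therefore found. ∎

**Proof of Theorem A.** First suppose we have a network without ports and a labeling with one defect. Let $F$ consist of the defect, and test its two consistent values. If neither gives a solution, $F$ is explored.

Apply Proposition 9. If there is no exit, the network has no solution. Otherwise take the edge $e$ of an exit and apply Proposition 11. Either we find a solution, or $F+e$ is explored and we repeat. There is at most one round per edge.

For a general instance, attach a free vertex to each variable that occurs once. Insert a ternary even-parity vertex in every edge, and attach its third edge to a new free vertex. This also removes loops. Any choice of one tuple per original constraint extends to a solution of this network.

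Replace the relations of the new free vertices by $\{0\}$, one at a time. Each replacement leaves a labeling with at most one defect, so the procedure above applies. If some stage is unsolvable, so is the original instance. Otherwise the last stage gives a solution of it. ∎

**Proof of Corollary C.** Give each applicant a port equal to the sum of that applicant's edges. This constraint is a tree of ternary relations $\{000,101,011\}$, or an equality if there is only one edge. All of these are delta-matroids.

By Lemma 2, the assignable sets of applicants form a delta-matroid, unless there are none. We use the greedy theorem for delta-matroids [2]: a linear function is maximized by taking coordinates in order of decreasing absolute weight, and fixing each to its preferred value whenever this remains feasible. Theorem A performs each feasibility test. ∎

**Scope.** We have not optimized the polynomial. When relations are given by oracles, exponential dependence on $d$ is unavoidable, by the lower bound for matroid parity [11]. Two stronger problems are not settled here: polynomial time for unbounded arity with explicitly listed tuples, and optimization with arbitrary weights on internal edges.
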